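\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate,esint}
\allowdisplaybreaks

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Pb}{\overline{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\f}{\frac}
\newcommand{\lesi}{\lesssim}
\newcommand{\vp}{\varphi}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\title[Dimension-free estimates for rough singular integrals]{Dimension-free weak type estimates for rough Calder\'on--Zygmund operators and Hermite expansions}
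\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Omega\in L\log L(\Sp)$ have mean zero. We prove that the singular integral with kernel $\Omega(x/|x|)/(|\Sp||x|^n)$ is of weak type $(1,1)$ with norm at most $C\|\Omega\|_{L\log L}$, where $C$ does not depend on $n$. For square integrable $\Omega$ the kernel may also depend on the input variable in a merely measurable way, and on the radius with bounded variation. We apply this to rough singular integrals and to Riesz transforms of all orders associated with the Hermite operator.
\end{abstract}

\maketitle

\section{Introduction}

This article is about the endpoint $p=1$ for singular integrals on $\RR^n$, including those attached to the Hermite operator $\LL=-\Delta+|x|^2$, when the kernel is rough and $n$ is large.

An $L^2$ bounded operator with a standard kernel is of weak type $(1,1)$, and further endpoint estimates follow from cancellation conditions. Bui and Ly \cite{BL} developed the latter theory for a class of Hermite--Calder\'on--Zygmund operators that contains the Hermite Riesz transforms of every order. Their theory, like the classical one, asks for H\"older regularity of the kernel and gives constants that depend on $n$. Each of these two features has a long history.

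Regularity is not needed for the homogeneous operators
\[
T_\Omega f(x)=\f{1}{|\Sp|}\,\mathrm{p.v.}\int_{\RR^n}\f{\Omega\big((x-y)/|x-y|\big)}{|x-y|^n}f(y)\,dy .
\]
Calder\'on and Zygmund \cite{CZ56} proved that $T_\Omega$ is bounded on $L^p$, $1<p<\infty$, if $\Omega\in L\log L(\Sp)$ has mean zero. Weak type estimates came much later. They are due to Christ \cite{Ch}, Christ and Rubio de Francia \cite{CR} and Hofmann \cite{Ho} in low dimensions, and to Seeger \cite{Se} in every dimension; see also \cite{Ta,DL}. The constants in these results depend on $n$.

As for the dimension, Stein \cite{St83} showed that the $L^p$ norms of the Riesz transforms are bounded uniformly in $n$, and asked whether the same holds for the weak $(1,1)$ norm \cite{St86}. Janakiraman \cite{Ja} obtained a bound of order $\log n$ for a class of kernels with an integral Lipschitz condition. Stein's question was recently answered by Ouyang, Spector and Stockdale \cite{OSS}, and their method has been carried over to other Riesz transforms in \cite{GM,Mu,Ou}. It solves an obstacle problem for a square root of the underlying operator and then uses the locality of the gradient. A general $T_\Omega$ has no such structure.

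One is thus led to ask whether a dimension-free endpoint estimate is a special property of Riesz transforms, or a general property of singular integrals.

\bigskip
We show that it holds throughout the class of Calder\'on and Zygmund, and for many operators that are not convolutions. To state the results, give $\Sp$ its rotation invariant \emph{probability} measure $d\theta$. On any probability space we put
\[
\|\omega\|_{L\log L}:=\inf\Big\{\lambda>0:\int \f{|\omega|}{\lambda}\log\Big(e+\f{|\omega|}{\lambda}\Big)\le 1\Big\}.
\]
With this normalisation a Riesz transform has $\|\Omega\|_{L\log L}\sim\|\Omega\|_{L^2}\sim1$ in every dimension. For $0<a<b<\infty$, let $T_\Omega^{a,b}$ be the operator obtained by restricting the integral to $a<|x-y|<b$.

\begin{Theorem}[Rough convolution operators]\label{thm:conv}
There is an absolute constant $C$ such that, for every $n\ge1$, every $\Omega\in L\log L(\Sp)$ with mean zero, and all $0<a<b<\infty$,
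\[
\|T^{a,b}_\Omega f\|_{L^{1,\infty}(\RR^n)}\le C\|\Omega\|_{L\log L}\|f\|_{L^1(\RR^n)} .
\]
As $a\to0$ and $b\to\infty$, the functions $T_\Omega^{a,b}f$ converge in measure, and their limit $T_\Omega f$ satisfies the same bound.
\end{Theorem}

Operators associated with $\LL$ do not commute with translations or dilations, so we also need a wider class of kernels.

\begin{Definition}[Rough Calder\'on--Zygmund kernels]\label{def:RCZ}
A measurable function $\Omega(y,r,\theta)$ on $\RR^n\times(0,\infty)\times\Sp$ belongs to $\mathrm{RCZ}$ if the following hold.
\begin{enumerate}[\upshape(i)]
\item For all $y$ and $r$, the function $\Omega(y,r,\cdot)$ lies in $L^2(\Sp)$ and has mean zero.
\item The quantity
\[
[\Omega]:=\sup_y\ \sup_{r_0<\dots<r_m}\Big(\|\Omega(y,r_0,\cdot)\|_{L^2}+\sum_{i=1}^m\|\Omega(y,r_i,\cdot)-\Omega(y,r_{i-1},\cdot)\|_{L^2}\Big)
\]
is finite.
\end{enumerate}
For such $\Omega$ we set
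\[
T^{a,b}_\Omega f(x):=\f1{|\Sp|}\int_{a<|x-y|<b}\Omega\Big(y,|x-y|,\f{x-y}{|x-y|}\Big)\f{f(y)}{|x-y|^n}\,dy .
\]
\end{Definition}

No regularity is imposed in $y$ or in $\theta$, and $L^2$ boundedness is not assumed.

\begin{Theorem}[Rough variable kernels]\label{thm:var}
There is an absolute constant $C$ such that, for every $n\ge1$, every $\Omega\in\mathrm{RCZ}$ and all $0<a<b<\infty$,
\[
\|T^{a,b}_\Omega f\|_{L^{1,\infty}(\RR^n)}\le C[\Omega]\,\|f\|_{L^1(\RR^n)} .
\]
If $\Omega$ does not depend on $r$, the truncations converge in measure and the limit satisfies the same bound.
\end{Theorem}

Theorem \ref{thm:conv} is Seeger's theorem with a constant free of the dimension, and the proof does not use his result. When $\Omega$ does not depend on $r$, the operators in Theorem \ref{thm:var} are the adjoints of the variable kernel operators whose $L^p$ theory was studied in \cite{CZ78,CDR}. We do not know of an earlier weak type estimate for them at this level of roughness, even in a fixed dimension. Our theorems contain the dimension-free bound for each individual Riesz transform. They do not contain the bound of \cite{OSS} for the full vector, and we do not treat maximal truncations.

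Some words on the proofs are in order. As in \cite{Ch,Se}, we seek geometric decay in the ratio between the scale of the kernel and the scale of the bad function. Two tools provide it. The first is a Calder\'on--Zygmund decomposition with absolute constants (Proposition \ref{prop:CZ}). It smooths the data by the heat semigroup, as in Duong and McIntosh \cite{DM}, and uses Hopf's ergodic theorem in place of a covering lemma, as in Stein and Str\"omberg \cite{SS}. It leaves a remainder of half the original mass, which is absorbed at the end.

The second tool is a change of centre for integrals along rays (Lemma \ref{lem:centre}). In the spirit of Pisier \cite{Pi} we replace the sphere by Gauss space. By duality we must then control the function $\xi\mapsto\int g(y+r\xi)\,dr/r$ for $y$ in a possibly very thin set, and we expand it in Hermite polynomials. The terms of low degree are handled by cancellation. A term of high degree $k$ oscillates at scale $k^{-1/2}$, and we cut each ray into segments somewhat longer than this. Averages over such short segments hardly change when the centre $y$ makes a small Brownian move. We may therefore replace $y$ by a Lebesgue typical point, where Plancherel's theorem gives a gain.

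Section \ref{sec:tools} sets up these tools, and Section \ref{sec:proofs} proves the main results. Section \ref{sec:app} contains applications to the Hermite operator. The facts we need about Hermite expansions, and the proof of Lemma \ref{lem:centre}, are in the two appendices.

\bigskip
{\bf Notation:}
Constants in $\lesi$, $\sim$ and $O(\cdot)$ are absolute unless a subscript says otherwise. We write $\gamma$ for the standard Gaussian measure on $\RR^n$ and $G$ for a random vector with law $\gamma$. The norm of $L^2(\gamma)$ is $\|\cdot\|_\gamma$, and $\|\Phi\|_\circ:=\|\Phi-\EE\Phi(G)\|_\gamma$. Tensors carry the Hilbert--Schmidt norm, and $\fint$ denotes an average. We put
\[
P_tg(y):=\EE g(y+\sqrt t\,G),\qquad \Pb_t:=\f1t\int_0^tP_s\,ds,\qquad \MM g:=\sup_{t>0}\Pb_t|g| .
\]
Finally, $M_\xi g(x):=\sup_{\rho>0}\fint_{-\rho}^{\rho}|g(x+u\xi)|\,du$. By the one-dimensional maximal theorem, $M_\xi$ is bounded on $L^p(\RR^n)$ for $p>1$, uniformly in $n$ and $\xi$.

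\section{A decomposition and Gaussian ray integrals}\label{sec:tools}

We begin with two properties of the averages $\Pb_t$. The Hopf--Dunford--Schwartz theorem \cite[Chapter VIII.7]{DS} gives
\begin{equation}\label{eq:hopf}
|\{\MM g>\lambda\}|\le\|g\|_1/\lambda,\qquad \|\MM g\|_2\lesi\|g\|_2 .
\end{equation}

\begin{Lemma}[Smoothness of heat averages]\label{lem:smooth}
Let $|\psi|\le1$, $T>0$ and $h=\Pb_T\psi$. Then for all $t>0$ and $y\in\RR^n$,
\[
|\nabla h|\le 2T^{-1/2},\qquad |P_th-h|\le 2t/T,\qquad \EE|h(y+\sqrt t\,G)-h(y)|^2\le 8t/T .
\]
\end{Lemma}
\begin{proof}
We have $\nabla P_s\psi(y)=s^{-1/2}\EE[G\,\psi(y+\sqrt s\,G)]$. Bessel's inequality gives $|\nabla P_s\psi|\le s^{-1/2}$, and the first bound follows. The second follows from $T(P_t-I)\Pb_T=\int_T^{T+t}P_s\,ds-\int_0^tP_s\,ds$. The third follows from the first two and the Gaussian Poincar\'e inequality.
\end{proof}

\subsection{A Calder\'on--Zygmund decomposition with absolute constants}

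Let $0\le f\in L^1(\RR^n)$ and $\tau_0>0$. Define
\[
O:=\{\MM f>1\},\qquad O^*:=\{\MM\one_O>1/4\}.
\]
For $y\in\RR^n$, let $\tau(y)$ be the least $\tau\in\{\tau_0,4\tau_0,4^2\tau_0,\dots\}$ such that
\begin{equation}\label{eq:stop}
\Pb_\tau\one_O(y)\le1/2 .
\end{equation}
It exists because $O$ has finite measure. We put
\[
f_\tau:=f\one_{\{\tau(\cdot)=\tau\}},\qquad \phi_\tau:=\Pb_\tau\big(\one_{O^c}\Pb_\tau f_\tau\big),\qquad \phi:=\sum_\tau\phi_\tau .
\]

\begin{Proposition}[Decomposition]\label{prop:CZ}
The following hold.
\begin{enumerate}[\upshape(a)]
\item $|O^*|\le4\|f\|_1$.
\item If $\tau(y)>\tau_0$, then $\PP(y+rG\notin O^*)\lesi r^2/\tau(y)$ for all $r>0$.
\item $\|\phi\|_2^2\le6\|f\|_1$.
\end{enumerate}
\end{Proposition}
\begin{proof}
Part (a) follows from two applications of \eqref{eq:hopf}. For (b), let $h=\Pb_{\tau(y)/4}\one_O$. Then $h(y)>1/2$ by the minimality of $\tau(y)$, while $h\le1/4$ outside $O^*$. Now apply Lemma \ref{lem:smooth} and Chebyshev's inequality.

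For (c), let $e_\tau=\one_{O^c}\Pb_\tau f_\tau$. On nonnegative functions we have $\Pb_\tau P_s\le3\Pb_{3\tau}$ whenever $s\le2\tau$. Hence
\[
\|\phi\|_2^2\le2\sum_\tau\Big\langle e_\tau,\sum_{\tau'\le\tau}\Pb_\tau\Pb_{\tau'}^{\,2}f_{\tau'}\Big\rangle\le6\sum_\tau\langle e_\tau,\Pb_{3\tau}f\rangle\le6\sum_\tau\|e_\tau\|_1\le6\|f\|_1,
\]
since $\MM f\le1$ on $O^c$.
\end{proof}

\subsection{Ray integrals}

For a compact interval $J\subset(0,\infty)$ and $y\in\RR^n$, define a function on Gauss space by
\[
H_Jg(y)(\xi):=\int_Jg(y+r\xi)\,\f{dr}r .
\]
Our first estimate follows the Fourier transform method of \cite{DR}.

\begin{Lemma}[$L^2$ estimate]\label{lem:L2}
We have $\big\|\sup_J\|H_Jg(\cdot)\|_\circ\big\|_{L^2(\RR^n)}\lesi\|g\|_2$.
\end{Lemma}
\begin{proof}
Let $S_jg$ be $H_{[2^j,2^{j+1}]}g$ minus its Gaussian mean. This is a Fourier multiplier with values in $L^2(\gamma)$. Its symbol $m_j$ satisfies
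\[
\|m_j(\zeta)\|_\gamma\lesi\min\big\{2^j|\zeta|,(2^j|\zeta|)^{-1/2}\big\}.
\]
The first bound comes from $|e^{iu}-1|\le|u|$. The second comes from integration by parts in $r$ and the estimate
\begin{equation}\label{eq:slab}
\EE\min\{1,|\zeta\cdot G|^{-2}\}\lesi|\zeta|^{-1}.
\end{equation}
Thus $S=\sum_jS_j$ is bounded on $L^2$. Write
\[
\sum_{j\ge k}S_j=\Pb_{4^k}S+\mathcal E_k,\qquad \mathcal E_k:=(I-\Pb_{4^k})\sum_{j\ge k}S_j-\Pb_{4^k}\sum_{j<k}S_j .
\]
The symbol of $\mathcal E_k$ obeys the same bound as $m_k$, so $\sum_k\|\mathcal E_kg\|_2^2\lesi\|g\|_2^2$. Also $\|\Pb_{4^k}Sg\|_\gamma\le\MM(\|Sg\|_\gamma)$. Together with \eqref{eq:hopf}, this handles intervals with dyadic endpoints. A general $J$ has at most two further pieces, each inside a dyadic interval, and they are pointwise $\lesi M_\xi g(y)$.
\end{proof}

We next isolate the part of high Hermite degree. For $\Phi\in L^2(\gamma)$ and $0<v<1$, set
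\[
U_v\Phi(\xi):=(P_v\Phi)(\sqrt{1-v}\,\xi),\qquad D_v\Phi(\xi):=(\nabla P_v\Phi)(\sqrt{1-v}\,\xi).
\]
Fix $g$ with $|g|\le1$ and a parameter $N\ge100$. Define
\[
Q_J[g](y):=\int_0^{N^{-4}}\|D_vH_Jg(y)\|_\gamma^2\,dv .
\]
We shall compare this with averages over short segments. Put
\begin{align*}
A_\sigma(x,\xi)&:=\fint_0^{N\sqrt\sigma}(\nabla P_\sigma g)(x+u\xi)\,du,\\
\Psi_R(z)&:=\f1R\int_{R/2}^{2R}\int_0^{4N^{-4}R^2}\EE|A_\sigma(z+\rho G,G)|^2\,d\sigma\,d\rho .
\end{align*}

\begin{Lemma}[Change of centre]\label{lem:centre}
Let $J\subset[R,2R]$ and $0\le t\le2N^{-4}R^2$. Then, for every $y\in\RR^n$,
\[
Q_J[g](y)\lesi N^{-2}+P_t\Psi_R(y).
\]
\end{Lemma}
The proof is given in Appendix \ref{app:centre}. The next lemma shows that $\Psi_R$ is small on average, simultaneously for all $R$.

\begin{Lemma}[Short segments]\label{lem:Psi}
Suppose that $|g|\le\one_E$, where $|E|<\infty$. Then $\Psi_R\lesi1$, and $\Psi^*:=\sup_{R>0}\Psi_R$ satisfies $\|\Psi^*\|_2\lesi N^{-1/4}|E|^{1/2}$.
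\end{Lemma}
\begin{proof}
By Jensen's inequality,
\[
\Psi_R(z)\le\f1R\int_0^{4N^{-4}R^2}\int_{R/2}^{3R}P_{\rho^2}\big(|\nabla P_\sigma g|^2\big)(z)\,d\rho\,d\sigma .
\]
The substitution $r^2=\rho^2+\sigma$ and Lemma \ref{lem:herm}(d) show that this is $O(1)$.

Now let $\Theta(x,\xi)=\int_0^\infty|A_\sigma(x,\xi)|^2d\sigma$, and take its norms with respect to $dx\,d\gamma(\xi)$. We have $\Psi^*\le4\,\EE\, M_G[\Theta(\cdot,G)]$, so $\|\Psi^*\|_2\lesi\|\Theta\|_2$. We estimate $\Theta$ in $L^1$ and in $L^3$.

By Plancherel's theorem, with the unitary Fourier transform, and by \eqref{eq:slab},
\[
\|\Theta\|_1\lesi\int|\widehat g(\zeta)|^2\int_0^\infty\f{|\zeta|^2e^{-\sigma|\zeta|^2}}{N\sqrt\sigma\,|\zeta|}\,d\sigma\,d\zeta\lesi N^{-1}|E| .
\]
Next let $\mathcal G=\int_0^\infty|\nabla P_\sigma g|^2d\sigma$. For $\psi\ge0$, Jensen's inequality gives $\int\Theta(\cdot,\xi)\psi\le2\int\mathcal G\,M_\xi\psi$. Hence $\|\Theta\|_3\lesi\|\mathcal G\|_3$.

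It is a classical Littlewood--Paley estimate that $\|\mathcal G\|_3\lesi\|g\|_6^2$ with an absolute constant, and we recall the reason. One has $|\nabla P_{2\sigma}g|^2\le P_\sigma(|\nabla P_\sigma g|^2)$. Let $X$ be Brownian motion started from Lebesgue measure. Then $\int_0^TP_\sigma(|\nabla P_\sigma g|^2)(x)\,d\sigma$ is the conditional expectation, given $X_T=x$, of the quadratic variation of the martingale $P_{T-u}g(X_u)$. The estimate therefore follows from the Burkholder--Davis--Gundy inequality.

Thus $\|\Theta\|_3\lesi|E|^{1/3}$, and $\|\Theta\|_2\le\|\Theta\|_1^{1/4}\|\Theta\|_3^{3/4}\lesi N^{-1/4}|E|^{1/2}$.
\end{proof}

\subsection{Decay away from the stopping scale}

We keep the notation of Proposition \ref{prop:CZ}. For $s\in\ZZ$ and $\tau=\tau(y)$, define
\[
a_s(y):=\sup_J\big\|H_J(g-\Pb_\tau^{\,2}g)(y)\big\|_\circ ,
\]
where $J$ runs over the intervals contained in $[2^s\sqrt\tau,2^{s+1}\sqrt\tau]\cap[\sqrt{\tau_0},\infty)$. We put $a_s(y)=0$ if there are none.

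\begin{Proposition}[Decay estimate]\label{prop:decay}
Let $|g|\le\one_E$, where $|E|<\infty$ and $E\cap O^*=\emptyset$. Then
\[
\int f\,a_s\lesi2^{-|s|/32}\big(\|f\|_1+|E|\big),\qquad s\in\ZZ .
\]
\end{Proposition}
\begin{proof}
We write $\tau=\tau(y)$ and consider two cases.

\underline{Case 1: $s<0$.} We may assume that $\tau>\tau_0$. Proposition \ref{prop:CZ}(b) gives $\|g(y+r\,\cdot)\|_\gamma\lesi r/\sqrt\tau$. Lemma \ref{lem:smooth} and the Poincar\'e inequality give $\|\Pb_\tau^{\,2}g(y+r\,\cdot)\|_\circ\lesi r/\sqrt\tau$. Hence $a_s(y)\lesi2^s$.

\underline{Case 2: $s\ge0$.} Put $N=2^{s/4}$. Since $a_s\le2$, we may assume that $N\ge100$. Set
\[
R=2^s\sqrt\tau=N^4\sqrt\tau,\qquad v_0=N^{-4},\qquad T=N^{-4}R^2=N^4\tau .
\]
For $J\subset[R,2R]$, Lemma \ref{lem:herm}(a) gives
\begin{equation}\label{eq:split}
\|H_J(g-\Pb_\tau^{\,2}g)(y)\|_\gamma^2=\|U_{v_0}H_J(g-\Pb_\tau^{\,2}g)(y)\|_\gamma^2+Q_J[g-\Pb_\tau^{\,2}g](y).
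\end{equation}

For the first term, recall that $\Pb_\tau^{\,2}$ is an average of operators $P_t$ with $0\le t\le2\tau$. Let $\vp_r(\xi)=g(y+r\xi)$ and $\tilde r=\sqrt{r^2+t}$. Then $P_tg(y+r\xi)=U_{t/\tilde r^2}\vp_{\tilde r}(\xi)$, so Lemma \ref{lem:herm}(b) gives
\[
\big\|U_{v_0}\big[P_tg(y+r\,\cdot)-\vp_{\tilde r}\big]\big\|_\gamma\lesi\f{\tau}{R^2v_0}=N^{-4}.
\]
A change of variables gives $\big|\int_J(\vp_{\tilde r}-\vp_r)\,dr/r\big|\lesi\tau/R^2$. So the first term in \eqref{eq:split} is $O(N^{-8})$.

For the second term, let $h_\tau=\Pb_TP_T\Psi_R$. Averaging Lemma \ref{lem:centre} over $T\le t\le2T$ shows that $Q_J[g]\lesi N^{-2}+h_\tau$ everywhere. By convexity, $Q_J[\Pb_\tau^{\,2}g]\le\Pb_\tau^{\,2}Q_J[g]$. Since $\Psi_R\lesi1$, Lemma \ref{lem:smooth} gives $\Pb_\tau^{\,2}h_\tau\le h_\tau+O(N^{-4})$. We conclude that
\begin{equation}\label{eq:as}
a_s(y)^2\lesi N^{-2}+h_\tau(y).
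\end{equation}

Now define a measure $\kappa_y$ by $\int\psi\,d\kappa_y=\Pb_\tau(\one_{O^c}\Pb_\tau\psi)(y)$. By \eqref{eq:stop} it has mass at least $1/2$. It is dominated by an average of the laws of $y+\sqrt t\,G$ with $t\le2\tau$. The last estimate in Lemma \ref{lem:smooth} therefore gives
\[
h_\tau(y)\le2\int h_\tau\,d\kappa_y+O(N^{-2}).
\]
Observe that $\int f_\tau(y)\int h_\tau\,d\kappa_y\,dy=\int\phi_\tau h_\tau$, and that $h_\tau\le2\MM\Psi^*$ for every $\tau$. We integrate \eqref{eq:as} against $f$ and use \eqref{eq:hopf}, Proposition \ref{prop:CZ}(c) and Lemma \ref{lem:Psi} to obtain
\[
\int f\,a_s^2\lesi N^{-2}\|f\|_1+\int\phi\,\MM\Psi^*\lesi N^{-2}\|f\|_1+N^{-1/4}\|f\|_1^{1/2}|E|^{1/2}.
\]
Since $N^{-1/4}=2^{-s/16}$, the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{The Gaussian model}

Let $\I$ be a finite family of compact intervals in $(0,\infty)$. Let $F=(F_I)_{I\in\I}$ be integrable functions on $(\RR^n\times\RR^n,dy\,d\gamma)$ with $\EE F_I(y,G)=0$ for every $y$. Define
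\[
T_IF_I(x):=\int_I\EE F_I(x-rG,G)\,\f{dr}r,\qquad TF:=\sum_{I\in\I}T_IF_I .
\]
For bounded $g$ we have
\begin{equation}\label{eq:dual}
\int TF\cdot g=\sum_{I\in\I}\int\EE\big[F_I(y,G)\,H_Ig(y)(G)\big]\,dy .
\end{equation}

\begin{Theorem}[Gaussian form]\label{thm:gauss}
We have $\|TF\|_{L^{1,\infty}}\lesi\|f\|_1$ in each of the following cases.
\begin{enumerate}[\upshape(A)]
\item $F_I(y,\cdot)\in L^2(\gamma)$ for all $I$, and $f(y):=\sum_I\|F_I(y,\cdot)\|_\gamma$.
\item $\I=\{I\}$ and $F_I(y,\xi)=\psi(y)\omega(\xi)$, where $\|\omega\|_{L\log L(\gamma)}=1$, and $f:=|\psi|$.
\end{enumerate}
\end{Theorem}
\begin{proof}
We first check that in both cases
\begin{equation}\label{eq:TL2}
\|TF\|_2\lesi\|f\|_2 .
\end{equation}
In case (A) this follows from \eqref{eq:dual}, the mean zero condition and Lemma \ref{lem:L2}. In case (B), the operator acts on $\psi$ by the Fourier multiplier
\[
\EE\Big[\omega(G)\int_I\big(e^{-ir\zeta\cdot G}-\one_{\{r|\zeta|\le1\}}\big)\f{dr}r\Big].
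\]
The inner integral is $O(1+|\log|G_1||)$, where $G_1=\zeta\cdot G/|\zeta|$. Since $\exp(\f12|\log|G_1||)$ is integrable, Young's inequality shows that the multiplier is $O(1)$.

Fix $n$ and $\I$, and in case (B) fix $\omega$. Let $\mathcal C$ be the best constant in the inequality to be proved. It is finite, because $\|TF\|_1\lesi_\I\|f\|_1$. Choose $\tau_0$ so that every $I\in\I$ lies in $[\sqrt{\tau_0},\infty)$, and apply the construction of Proposition \ref{prop:CZ} to $f$. Let $F_\tau=F\one_{\{\tau(\cdot)=\tau\}}$. With all operators acting in the variable $y$, write $F=F^{\rm bad}+F^{\rm good}+F^{\rm rem}$, where
\begin{gather*}
F^{\rm bad}=\sum_\tau\big(F_\tau-\Pb_\tau^{\,2}F_\tau\big),\\
F^{\rm good}=\sum_\tau\Pb_\tau\big(\one_{O^c}\Pb_\tau F_\tau\big),\qquad
F^{\rm rem}=\sum_\tau\Pb_\tau\big(\one_{O}\Pb_\tau F_\tau\big).
\end{gather*}
Each piece belongs to the same class, (A) or (B), as $F$. The size function of $F^{\rm good}$ is at most $\phi$. By \eqref{eq:stop}, the size function of $F^{\rm rem}$ has integral at most $\f12\|f\|_1$. Hence, for $\lambda\ge1$,
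\begin{equation}\label{eq:goodrem}
|\{|TF^{\rm good}|>\lambda\}|\lesi\|f\|_1,\qquad |\{|TF^{\rm rem}|>6\lambda\}|\le\f{\mathcal C}{12\lambda}\|f\|_1 .
\end{equation}

Let $E=\{|TF^{\rm bad}|>\lambda\}\setminus O^*$, which has finite measure. Choose $g$ with $|g|\le\one_E$ and $\int TF^{\rm bad}\cdot g=\int_E|TF^{\rm bad}|$. By \eqref{eq:dual},
\[
\lambda|E|\le\int\sum_{I\in\I}\sum_{s\in\ZZ}\big|\EE\big[F_I(y,G)\,\Phi_{I,s,y}(G)\big]\big|\,dy .
\]
Here $\Phi_{I,s,y}=H_J(g-\Pb_\tau^{\,2}g)(y)$, with $\tau=\tau(y)$ and $J=I\cap[2^s\sqrt\tau,2^{s+1}\sqrt\tau]$. Thus $|\Phi_{I,s,y}|\le2$ and $\|\Phi_{I,s,y}\|_\circ\le a_s(y)$.

Suppose that $w$ has mean zero and $\|w\|_{L\log L(\gamma)}\le1$. We subtract the mean of $\Phi_{I,s,y}$ and split $w$ at height $2^{|s|/64}$. This gives
\[
\sum_s\big|\EE[w\,\Phi_{I,s,y}]\big|\le\sum_s\Big(2^{|s|/64}a_s(y)+4\,\EE\big[|w|\one_{\{|w|>2^{|s|/64}\}}\big]\Big)\lesi1+\sum_s2^{|s|/64}a_s(y).
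\]
In both cases $\sum_I\|F_I(y,\cdot)\|_{L\log L}\lesi f(y)$. Proposition \ref{prop:decay} now yields
\[
\lambda|E|\le C_0\big(\|f\|_1+|E|\big)
\]
with an absolute constant $C_0\ge1$. Taking $\lambda=2C_0$, we get $|E|\le\|f\|_1$. Combining this with \eqref{eq:goodrem} and Proposition \ref{prop:CZ}(a), we find that
\[
8\lambda\,|\{|TF|>8\lambda\}|\le\big(C_1+\tfrac23\mathcal C\big)\|f\|_1,
\]
where $C_1$ is absolute. By homogeneity $\mathcal C\le C_1+\f23\mathcal C$, and so $\mathcal C\le3C_1$.
\end{proof}

To return to the sphere, let $F\in L^1(\RR^n\times\Sp)$ and put
\[
\mathcal T_IF(x):=\int_I\int_{\Sp}F(x-r\theta,\theta)\,d\theta\,\f{dr}r,\qquad \widetilde F(y,\xi):=F(y,\xi/|\xi|).
\]
Since $|G|$ and $G/|G|$ are independent, $T_I\widetilde F=\EE\,\mathcal T_{|G|I}F$. The symmetric difference of $|G|I$ and $\sqrt n\,I$ has $dr/r$ measure at most $2|\log(|G|/\sqrt n)|$, whose expectation is bounded uniformly in $n$. Therefore
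\begin{equation}\label{eq:transfer}
\big\|T_I\widetilde F-\mathcal T_{\sqrt n\,I}F\big\|_1\lesi\|F\|_{L^1(\RR^n\times\Sp)} .
\end{equation}
The map $F\mapsto\widetilde F$ preserves means, $L^2$ norms and $L\log L$ norms in the second variable. Hence Theorem \ref{thm:gauss} also holds with $\Sp$ in place of Gauss space and $\mathcal T_I$ in place of $T_I$.

\subsection{Proof of Theorem \ref{thm:conv}}

We have $T_\Omega^{a,b}f=\mathcal T_{[a,b]}(f\otimes\Omega)$, so the estimate is the spherical form of Theorem \ref{thm:gauss}(B). For $f\in C_c^\infty$ the truncations converge uniformly, because $\Omega$ has mean zero. Density and the uniform weak type bound give convergence in measure for every $f\in L^1$. The bound passes to the limit by Fatou's lemma.

\subsection{Proof of Theorem \ref{thm:var}}

Take a partition $a=r_0<\dots<r_{m+1}=b$ with $r_{i+1}/r_i\le e^\delta$. Let $\Omega^\delta(y,r,\cdot)=\Omega(y,r_i,\cdot)$ for $r_i\le r<r_{i+1}$. Then $T^{a,b}_{\Omega^\delta}f=\sum_{i=0}^m\mathcal T_{[r_i,b]}F_i$, where
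\[
F_0(y,\cdot)=f(y)\Omega(y,r_0,\cdot),\qquad F_i(y,\cdot)=f(y)\big(\Omega(y,r_i,\cdot)-\Omega(y,r_{i-1},\cdot)\big)\quad(i\ge1).
\]
We have $\sum_i\|F_i(y,\cdot)\|_{L^2}\le[\Omega]|f(y)|$. So the spherical form of Theorem \ref{thm:gauss}(A) gives the required bound for $\Omega^\delta$. Since
\[
\|T^{a,b}_\Omega f-T^{a,b}_{\Omega^\delta}f\|_1\le\delta[\Omega]\|f\|_1,
\]
we may let $\delta\to0$.

Suppose now that $\Omega$ does not depend on $r$. Approximate $f(y)\Omega(y,\theta)$ in $L^1(\RR^n;L^2(\Sp))$ by finite sums $\sum_j\psi_j(y)\Omega_j(\theta)$, with $\psi_j\in C_c^\infty$ and $\Omega_j$ of mean zero. Convergence in measure then follows as in the proof of Theorem \ref{thm:conv}.

\begin{Remark}\label{rem:BV}
The same argument applies on Gauss space. Suppose that $F(y,r,\cdot)\in L^2(\gamma)$ has mean zero, and that the map $r\mapsto F(y,r,\cdot)$ has supremum and total variation on $[a,b]$ at most $f(y)$. Then $\int_a^b\EE F(x-rG,r,G)\,dr/r$ has $L^{1,\infty}$ norm $\lesi\|f\|_1$.
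\end{Remark}

\section{Applications}\label{sec:app}

We now turn to two families of operators associated with $\LL$.

\subsection{Rough Hermite--Calder\'on--Zygmund operators}

Let $\varrho(y)=(1+|y|)^{-1}$ be the critical radius of $\LL$, and let $\mu>0$. Consider the kernel
\[
K(x,y)=\f{\Omega_0\big(y,(x-y)/|x-y|\big)}{|\Sp|\,|x-y|^n}\Big(1+\f{|x-y|}{\varrho(y)}\Big)^{-\mu}.
\]
If $\Omega_0$ is bounded, then $K$ has the size and decay required of a Hermite--Calder\'on--Zygmund kernel in \cite{BL}. It need not satisfy either of the regularity conditions imposed there.

\begin{Theorem}[Rough Hermite kernels]
Suppose that $\Omega_0(y,\cdot)$ has mean zero and $L^2(\Sp)$ norm at most $1$ for every $y$. Then the truncated singular integrals with kernel $K$ are of weak type $(1,1)$, with a constant independent of $n$, $\mu$ and the truncation.
\end{Theorem}
\begin{proof}
The factor $(1+r/\varrho(y))^{-\mu}$ decreases in $r$ from $1$ to $0$. So Theorem \ref{thm:var} applies with $[\Omega]\le2$.
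\end{proof}

\subsection{Riesz transforms}

Let $A_i=-\partial_i+x_i$ and $A_i^*=\partial_i+x_i$. Fix $k\ge1$. For each $\bi\in\{1,\dots,n\}^k$, choose a product $\mathcal A_\bi=\mathcal A_{i_1}\cdots\mathcal A_{i_k}$ in which every factor $\mathcal A_i$ is either $A_i$ or $A_i^*$. The Hermite Riesz transforms of order $k$ are the $L^2$ bounded operators $\mathcal R_\bi=\mathcal A_\bi\LL^{-k/2}$.

\begin{Theorem}[Hermite Riesz transforms]\label{thm:riesz}
There is a constant $C_k$, independent of $n$, such that for all $f_\bi\in L^1\cap L^2$,
\[
\Big\|\sum_\bi\mathcal R_\bi f_\bi\Big\|_{L^{1,\infty}}\le C_k\Big\|\Big(\sum_\bi|f_\bi|^2\Big)^{1/2}\Big\|_{L^1}.
\]
\end{Theorem}
\begin{proof}
Let $f=(\sum|f_\bi|^2)^{1/2}$. By the spectral theorem, $\Gamma(k/2)\sum\mathcal R_\bi f_\bi$ is the $L^2$ limit, as $\delta\to0$, of
\begin{equation}\label{eq:sub}
\int_\delta^\infty t^{k/2}\sum_\bi\mathcal A_\bi e^{-t\LL}f_\bi\,\f{dt}t .
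\end{equation}
It suffices to bound \eqref{eq:sub} uniformly in $0<\delta<1$. Let $p_s$ be the density of $\sqrt s\,G$. Mehler's formula \cite{Th} reads $e^{-t\LL}(x,y)=c(t,y)\,p_s(x-m)$, where
\[
s=\tanh2t,\qquad m=\f y{\cosh2t},\qquad c(t,y)=(\cosh2t)^{-n/2}e^{-s|y|^2/2}.
\]

Put $\xi=(x-m)/\sqrt s$, $\mathsf a_i=\partial_{\xi_i}$ and $\mathsf c_i=\xi_i-\partial_{\xi_i}$. On functions of the form $q(\xi)p_s(x-m)$, the operator $\mathcal A_i$ acts on $q$ as
\[
\pm s^{-1/2}\mathsf c_i+m_i+\sqrt s\,(\mathsf c_i+\mathsf a_i).
\]
We expand the product and move every $\mathsf a_i$ to the right, using $[\mathsf a_i,\mathsf c_j]=\delta_{ij}$ and $\mathsf a_i1=0$. This gives
\[
\sum_\bi f_\bi(y)\mathcal A_\bi\big[p_s(x-m)\big]=s^{-k/2}\big(\omega_y(\xi)+e_{t,y}(\xi)\big)p_s(x-m),
\]
where $\omega_y=\sum_\bi\pm f_\bi(y)\,\mathsf c_{i_1}\cdots\mathsf c_{i_k}1$. The polynomial $\omega_y$ has mean zero, does not depend on $t$, and satisfies $\|\omega_y\|_\gamma\le\sqrt{k!}\,f(y)$.

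Each of the $O_k(1)$ terms in $e_{t,y}$ has the same form as $\omega_y$, after the tensor $(\pm f_\bi(y))$ has undergone between $1$ and $k$ of the following operations:
\begin{itemize}
\item contraction of one index with $\sqrt s\,m$;
\item a trace over two indices, together with a factor $s$;
\item multiplication by $s$.
\end{itemize}
A trace increases the Hilbert--Schmidt norm by a factor of at most $\sqrt n$. So, with $\epsilon=s\sqrt n+\sqrt s\,|y|$,
\[
\|e_{t,y}\|_\gamma\lesi_k(\epsilon+\epsilon^k)f(y).
\]

Next we move the centre from $m$ to $y$. Each directional derivative of $\omega_yp_1$ has $L^1$ norm $O_k(f(y))$, and $|y-m|/\sqrt s\le\sqrt s\,|y|\le\epsilon$. Hence replacing $m$ by $y$ in $\omega_y((x-m)/\sqrt s)\,p_s(x-m)$ costs $O_k(\epsilon f(y))$ in $L^1(dx)$.

For $t\le1$ we have $s\sim t$ and $c(t,y)\le\exp(-c_0(nt^2+t|y|^2))$ with $c_0>0$ absolute. For $t\ge1$ we have $c(t,y)\le(\cosh2t)^{-n/2}e^{-|y|^2/4}$. It follows that
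\[
\int_0^\infty(t/s)^{k/2}c(t,y)(\epsilon+\epsilon^k)\f{dt}t+\int_1^\infty(t/s)^{k/2}c(t,y)\f{dt}t\lesi_k1 .
\]
Thus, up to an error of $L^1$ norm $O_k(\|f\|_1)$, the function \eqref{eq:sub} equals
\[
\int_\delta^1\int_{\RR^n}(t/s)^{k/2}c(t,y)\,\omega_y\Big(\f{x-y}{\sqrt s}\Big)p_s(x-y)\,dy\,\f{dt}t .
\]
After the substitution $r=\sqrt s$, this has the form in Remark \ref{rem:BV}, with
\[
F(y,r,\cdot)=(t/s)^{k/2}\,\f{\sinh2t\cosh2t}{t}\,c(t,y)\,\omega_y .
\]
The first two factors are smooth on $0\le t\le1$ and independent of $n$. The factor $c(t,y)$ lies in $[0,1]$ and decreases in $t$. So the supremum and the total variation of $F(y,\cdot,\cdot)$ are $O_k(f(y))$, and the theorem follows.
\end{proof}

\appendix
\section{Identities and estimates for Hermite expansions}\label{app:herm}

Write $\Phi\in L^2(\gamma)$ as $\sum_{k\ge0}\Phi_k$, where $\Phi_k$ is a combination of Hermite polynomials of degree $k$. The gradients of the $\Phi_k$ are mutually orthogonal, and so are their Hessians. Moreover
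\[
\|\nabla\Phi_k\|_\gamma^2=k\|\Phi_k\|_\gamma^2,\qquad \|\nabla^2\Phi_k\|_\gamma^2=k(k-1)\|\Phi_k\|_\gamma^2 .
\]
By Mehler's formula,
\[
U_v\Phi=\sum_k(1-v)^{k/2}\Phi_k,\qquad D_v\Phi=\sum_k(1-v)^{(k-1)/2}\nabla\Phi_k .
\]

\begin{Lemma}\label{lem:herm}
Let $\Phi\in L^2(\gamma)$.
\begin{enumerate}[\upshape(a)]
\item For $0<v_0<1$, we have $\|\Phi\|_\gamma^2=\|U_{v_0}\Phi\|_\gamma^2+\int_0^{v_0}\|D_v\Phi\|_\gamma^2\,dv$.
\item For $0<v,v'\le1/2$, we have $\|U_v(I-U_{v'})\Phi\|_\gamma\lesi(v'/v)\|\Phi\|_\gamma$. If in addition $v/2\le v'\le v$, then $\|(D_v-D_{v'})\Phi\|_\gamma\lesi(v-v')v^{-3/2}\|\Phi\|_\gamma$.
\item If $G,G'$ are independent with law $\gamma$, then
\[
\EE|\Phi(G)-\Phi(G\cos\beta+G'\sin\beta)|^2\le\beta^2\|\nabla\Phi\|_\gamma^2 .
\]
\item If $|g|\le1$ and $r>0$, then at every point of $\RR^n$,
\[
\int_0^{r^2}P_{r^2-\sigma}\big(|\nabla P_\sigma g|^2\big)\,d\sigma\le1,\qquad \int_0^{r^2}\sigma P_{r^2-\sigma}\big(|\nabla^2P_\sigma g|^2\big)\,d\sigma\le1 .
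\]
\end{enumerate}
\end{Lemma}
\begin{proof}
Each statement can be checked degree by degree. Part (a) is the identity $1=(1-v_0)^k+\int_0^{v_0}k(1-v)^{k-1}dv$. Part (b) follows from
\[
(1-v)^{k/2}kv'\lesi v'/v,\qquad k^{3/2}(1-v)^{(k-3)/2}\lesi v^{-3/2}.
\]
Part (c) follows from $2(1-\cos^k\beta)\le k\beta^2$. For (d), take $\Phi(\xi)=g(y+r\xi)$ and $\sigma=r^2v$. The two integrals at $y$ are then
\[
\sum_k\|\Phi_k\|_\gamma^2\int_0^1k(1-v)^{k-1}dv\quad\text{and}\quad\sum_k\|\Phi_k\|_\gamma^2\int_0^1k(k-1)v(1-v)^{k-2}dv .
\]
Each is at most $\|\Phi\|_\gamma^2\le1$.
\end{proof}

\section{Proof of the change of centre}\label{app:centre}

In this appendix we prove Lemma \ref{lem:centre}. By scaling we may take $R=1$. Fix $y$ and $t\le2N^{-4}$, and put
\[
w_\sigma=\nabla P_\sigma g,\qquad \vp_r(\xi)=g(y+r\xi).
\]
Recall that $|w_\sigma|\le\sigma^{-1/2}$. For now fix $0<v\le N^{-4}$ as well, and let $\eta=N\sqrt v\le1/N$. Then
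\[
D_vH_Jg(y)=\int_JW_r\,dr,\qquad W_r(\xi):=r^{-1}D_v\vp_r(\xi)=w_{r^2v}\big(y+r\sqrt{1-v}\,\xi\big),
\]
and $|W_r|\le v^{-1/2}$ for $r\ge1$. Below, an \emph{admissible error} is one whose $L^2$ norm is $O(\eta v^{-1/2})=O(N)$.

\medskip
\underline{Step 1: cutting the ray.} For $b\in J$, let
\[
\sigma=b^2v,\qquad \rho(r)=\sqrt{r^2-\sigma-t}.
\]
Let $J_b=[b,b^*]$, where $b^*$ is determined by $\rho(b^*)=\rho(b)+N\sqrt\sigma$. On $J_b$ we have $\rho'(r)=(1+O(\eta))\,b/\rho(b)$. Consequently, for every $r$ with $|r-b|=O(\eta)$,
\[
|J_b|=(1+O(\eta))\,\eta\sqrt{r^2-t}.
\]
It follows that the weight $\int_J|J_b|^{-1}\one_{J_b}(r)\,db$ is always $O(1)$. Outside an $O(\eta)$ neighbourhood of the endpoints of $J$, it equals $1+O(\eta)$ on $J$ and vanishes off $J$. So, up to an admissible error,
\begin{equation}\label{eq:B1}
D_vH_Jg(y)=\int_J\fint_{J_b}W_r\,dr\,db .
\end{equation}

\medskip
\underline{Step 2: freezing the smoothing time.} Fix $b$. For $r\in J_b$, let $v'=\sigma/r^2=(1+O(\eta))v$, and put
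\[
V_r(\xi):=r^{-1}D_{v'}\vp_r(\xi)=w_\sigma\big(y+\sqrt{r^2-\sigma}\,\xi\big).
\]
By Lemma \ref{lem:herm}(b), $W_r-V_r$ is an admissible error.

\medskip
\underline{Step 3: moving the centre.} Let $Z,G'$ be independent with law $\gamma$, and put $z=y+\sqrt t\,Z$. For $r\in J_b$ define
\[
G_r:=\f{\sqrt t\,Z+\rho(r)G'}{\sqrt{r^2-\sigma}}=Z\sin\beta_r+G'\cos\beta_r .
\]
Each $G_r$ has law $\gamma$, and $V_r(G_r)=w_\sigma(z+\rho(r)G')$. Since $\sin\beta_r=\sqrt{t/(r^2-\sigma)}$, we have
\[
|\beta_r-\beta_b|^2\lesi t\eta^2\lesi N^{-2}\sigma .
\]
Lemma \ref{lem:herm}(c) therefore gives
\[
\EE\big|V_r(G_b)-w_\sigma(z+\rho(r)G')\big|^2\lesi N^{-2}\sigma\,\Lambda(r,\sigma),\qquad \Lambda(r,\sigma):=P_{r^2-\sigma}\big(|\nabla^2P_\sigma g|^2\big)(y).
\]
The derivative $\rho'$ is constant on $J_b$ up to a factor $1+O(\eta)$. So, up to an admissible error,
\[
\fint_{J_b}w_\sigma(z+\rho(r)G')\,dr=A_\sigma(z+\rho(b)G',G').
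\]
We may compute the $L^2(\gamma)$ norm of $\fint_{J_b}V_r\,dr$ by evaluating this function at $G_b$. Combining the last two displays with Step 2, \eqref{eq:B1} and the Cauchy--Schwarz inequality in $b$, we arrive at
\begin{equation}\label{eq:B2}
\begin{split}
\|D_vH_Jg(y)\|_\gamma^2\lesi N^2&+N^{-2}\int_J\fint_{J_b}\sigma\Lambda(r,\sigma)\,dr\,db\\
&+\int_J\EE|A_\sigma(z+\rho(b)G',G')|^2\,db .
\end{split}
\end{equation}

\medskip
\underline{Step 4: integrating in $v$.} We integrate \eqref{eq:B2} over $0<v\le N^{-4}$. The first term contributes $N^{-2}$. In the other two we change variables from $(v,b)$ to $(\sigma,b)$, noting that $\sigma\le4N^{-4}$ and that the Jacobian is comparable to $1$.

For fixed $\sigma$, the intervals $J_b$ lie in $[1,3]$ and have length $\sim N\sqrt\sigma$. Hence, by Lemma \ref{lem:herm}(d), the second term contributes at most a constant times
\[
N^{-2}\int_1^3\int_0^{r^2}\sigma\Lambda(r,\sigma)\,d\sigma\,dr\lesi N^{-2}.
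\]
For fixed $\sigma$, the map $b\mapsto\rho(b)$ takes $J$ into $[1/2,2]$ with derivative comparable to $1$. Since $z$ is independent of $G'$, the third term contributes at most a constant times $\EE\Psi_1(z)=P_t\Psi_1(y)$. This proves Lemma \ref{lem:centre}. \qed

\begin{thebibliography}{99}

\bibitem{BL} T.~A. Bui and F.~K. Ly, \emph{Calder\'on--Zygmund operators and endpoint spaces for Hermite expansions}, arXiv preprint (2023).

\bibitem{CZ56} A.~P. Calder\'on and A. Zygmund, \emph{On singular integrals}, Amer. J. Math. 78 (1956), 289--309.

\bibitem{CZ78} A.~P. Calder\'on and A. Zygmund, \emph{On singular integrals with variable kernels}, Applicable Anal. 7 (1978), 221--238.

\bibitem{Ch} M. Christ, \emph{Weak type $(1,1)$ bounds for rough operators}, Ann. of Math. 128 (1988), 19--42.

\bibitem{CDR} M. Christ, J. Duoandikoetxea and J.~L. Rubio de Francia, \emph{Maximal operators related to the Radon transform and the Calder\'on--Zygmund method of rotations}, Duke Math. J. 53 (1986), 189--209.

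\bibitem{CR} M. Christ and J.~L. Rubio de Francia, \emph{Weak type $(1,1)$ bounds for rough operators, II}, Invent. Math. 93 (1988), 225--237.

\bibitem{DL} Y. Ding and X. Lai, \emph{Weak type $(1,1)$ bound criterion for singular integrals with rough kernel and its applications}, Trans. Amer. Math. Soc. 371 (2019), 1649--1675.

\bibitem{DS} N. Dunford and J.~T. Schwartz, \emph{Linear Operators, Part I}, Interscience, 1958.

\bibitem{DR} J. Duoandikoetxea and J.~L. Rubio de Francia, \emph{Maximal and singular integral operators via Fourier transform estimates}, Invent. Math. 84 (1986), 541--561.

\bibitem{DM} X.~T. Duong and A. McIntosh, \emph{Singular integral operators with non-smooth kernels on irregular domains}, Rev. Mat. Iberoamericana 15 (1999), 233--265.

\bibitem{GM} C.~E. Guti\'errez and J. Manfredi, \emph{A direct obstacle proof of a dimension-free weak-type $(1,1)$ bound for the Gaussian Riesz transforms}, arXiv:2610.26478.

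\bibitem{Ho} S. Hofmann, \emph{Weak $(1,1)$ boundedness of singular integrals with nonsmooth kernel}, Proc. Amer. Math. Soc. 103 (1988), 260--264.

\bibitem{Ja} P. Janakiraman, \emph{Weak-type estimates for singular integrals and the Riesz transform}, Indiana Univ. Math. J. 53 (2004), 533--555.

\bibitem{Mu} S. Mukherjee, \emph{Dimension-free weak $(1,1)$ estimates for Riesz transforms with constant drift}, arXiv:2609.21458.

\bibitem{Ou} E.~M. Ouhabaz, \emph{Weak type $(1,1)$ estimates for Riesz transforms of elliptic operators and magnetic Schr\"odinger operators}, arXiv:2610.19469.

\bibitem{OSS} Y. Ouyang, D. Spector and C.~B. Stockdale, \emph{A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform on $\RR^n$}, arXiv:2608.18068.

\bibitem{Pi} G. Pisier, \emph{Riesz transforms: a simpler analytic proof of P.~A. Meyer's inequality}, S\'eminaire de Probabilit\'es XXII, Lecture Notes in Math. 1321, Springer, 1988, 485--501.

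\bibitem{Se} A. Seeger, \emph{Singular integral operators with rough convolution kernels}, J. Amer. Math. Soc. 9 (1996), 95--105.

\bibitem{St83} E.~M. Stein, \emph{Some results in harmonic analysis in $\RR^n$, for $n\to\infty$}, Bull. Amer. Math. Soc. 9 (1983), 71--73.

\bibitem{St86} E.~M. Stein, \emph{Problems in harmonic analysis related to curvature and oscillatory integrals}, Proceedings of the International Congress of Mathematicians (Berkeley, 1986), 196--221.

\bibitem{SS} E.~M. Stein and J.-O. Str\"omberg, \emph{Behavior of maximal functions in $\RR^n$ for large $n$}, Ark. Mat. 21 (1983), 259--269.

\bibitem{Ta} T. Tao, \emph{The weak-type $(1,1)$ of $L\log L$ homogeneous convolution operator}, Indiana Univ. Math. J. 48 (1999), 1547--1584.

\bibitem{Th} S. Thangavelu, \emph{Lectures on Hermite and Laguerre Expansions}, Princeton University Press, 1993.

\end{thebibliography}

\end{document}
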